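\documentclass[11pt, letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathsf F}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\bj}{\mathbf j}
\newcommand{\bv}{\mathbf v}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
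\DeclareMathOperator{\var}{var}
\allowdisplaybreaks

\title{Semiclassical Measures on Anosov Surfaces Have a Liouville Component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a compact surface with Anosov geodesic flow, such as a surface of variable negative curvature. We show that every semiclassical measure dominates an explicit positive multiple of the Liouville measure: its Liouville component carries at least half of its Lyapunov exponent. The main step is an uncertainty principle for the typical orbits of an arbitrary singular invariant measure. Its analogue for the doubling map is false. The proof combines the nonlinearity of the stable holonomy with the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD18}.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth, closed, connected Riemannian surface whose geodesic flow $\varphi_t$ on $S^*M$ is Anosov. Every closed surface of negative curvature is of this kind. A semiclassical measure (Definition~\ref{def:sc}) records where in $S^*M$ a sequence of Laplace eigenfunctions lives as the eigenvalue grows. The Quantum Unique Ergodicity (QUE) conjecture \cite{RS94} predicts that the Liouville probability measure $\mu_L$ is the only one.

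The known general restrictions on these measures concern their entropy and their support. They allow a semiclassical measure to be singular with respect to $\mu_L$. In this paper we rule that out and bound the weight of the \emph{Liouville component} from below.

\subsection{Main results}
Let $E^+$ and $E^-$ be the unstable and stable bundles. For a finite invariant measure $\nu$, put
$$\lambda^+(\nu)=\int\ln\|d\varphi_1|_{E^+}\|\,d\nu .$$
Let $\lambda_{\min}>0$ be the infimum of $\lambda^+$ over invariant probability measures. Since $\mu_L$ is ergodic, the Lebesgue decomposition of an invariant probability measure has the form $\mu=\alpha\mu_L+\mu_s$, where $\alpha\in[0,1]$ and $\mu_s$ is invariant and singular.

\begin{theorem}\label{thm:main}
Let $\mu=\alpha\mu_L+\mu_s$ be a semiclassical measure on an Anosov surface. Then $\lambda^+(\mu_s)\le\alpha\,\lambda^+(\mu_L)$. In particular,
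$$\mu\ge c_M\,\mu_L,\qquad c_M=\frac{\lambda_{\min}}{\lambda_{\min}+\lambda^+(\mu_L)}.$$
\end{theorem}

If the curvature lies in $[-b^2,-a^2]$ with $0<a\le b$, then all positive Lyapunov exponents lie in $[a,b]$, so $c_M\ge a/(a+b)$. Passing to subsequences gives the first part of the next statement. The second part is immediate.

\begin{corollary}\label{cor:main}
For every open set $\Omega\subset M$ and every sequence of normalized eigenfunctions $u_j$ with eigenvalues tending to infinity,
$$\liminf_{j\to\infty}\int_\Omega|u_j|^2\ge c_M\frac{\operatorname{vol}\Omega}{\operatorname{vol}M}.$$
No ergodic measure other than $\mu_L$ is a semiclassical measure.
\end{corollary}

For example, in nonconstant negative curvature the measure of maximal entropy differs from $\mu_L$ \cite{Ka82}, so it is not a semiclassical measure. Theorem~\ref{thm:main} does not give $\alpha=1$, which would be QUE, and its proof is restricted to dimension two.

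Theorem~\ref{thm:main} follows from an uncertainty principle. In \S\ref{s:anosov} we define a time change $\psi_\tau$ of the geodesic flow, and unstable and stable horocycle flows $\fh^\pm_y$, such that $\psi_\tau\fh_y^\pm=\fh^\pm_{2^{\pm\tau}y}\psi_\tau$.

\begin{theorem}\label{thm:FUP}
Let $\nu$ be a $\psi$-invariant probability measure that is singular with respect to $\mu_L$, and let $\varepsilon>0$. There are $L\in\mathbb N$ and an open set $\cV\subset S^*M$ with $\nu(\cV)>1-\varepsilon$ such that the sets
$$D^\pm(z)=\{\lfloor2^Ly\rfloor:\ y\in[0,1),\ \psi_{\pm\tau}\fh_y^\pm z\in\cV\text{ for some }\tau\in[0,L]\}$$
satisfy, for all $z,z'\in S^*M$,
$$\Big\|\big(2^{-L/2}e^{2\pi ijk/2^L}\big)_{j\in D^-(z'),\,k\in D^+(z)}\Big\|_{\ell^2\to\ell^2}\le\varepsilon .$$
\end{theorem}

Here $\nu$ may have full support and dimension arbitrarily close to full. The analogue for the doubling map is false: the square root of a biased Bernoulli measure has a discrete Fourier transform whose squared modulus is a singular Riesz product. The proof must therefore use nonlinearity.

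\subsection{Previous results}
A recent survey is \cite{No26}. By quantum ergodicity \cite{Sh74,Ze87,CdV85}, almost all eigenfunctions in any orthonormal eigenbasis equidistribute. Lindenstrauss \cite{Li06} proved QUE for Hecke eigenfunctions on compact arithmetic surfaces.

Without arithmetic, there have been two lines of progress. The first concerns entropy. Anantharaman \cite{An08} showed that it is positive, and Anantharaman and Nonnenmacher \cite{AN07} that it is at least half the maximum in constant curvature. Rivi\`ere \cite{Ri10} proved $h_{KS}(\mu)\ge\frac12\lambda^+(\mu)$ on Anosov surfaces.

The second line concerns supports and rests on the fractal uncertainty principle \cite{BD18}. Dyatlov and Jin \cite{DJ18b} proved full support on hyperbolic surfaces. Dyatlov, Jin, and Nonnenmacher \cite{DJN22} proved it on Anosov surfaces. In higher dimensions, Athreya, Dyatlov, and Miller \cite{ADM24} and Kim and Miller \cite{KM25} showed that the support contains the cosphere bundle of a totally geodesic submanifold, for complex and real hyperbolic manifolds respectively. Kim and Miller contrast their theorem with the measure rigidity available in the arithmetic case, and that contrast is our starting point.

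Theorem~\ref{thm:main} implies full support. It also implies Rivi\`ere's bound, because $h_{KS}(\mu)\ge\alpha\lambda^+(\mu_L)\ge\frac12\lambda^+(\mu)$. Those two results together do not exclude the Gibbs measures of small perturbations of the geometric potential, whereas Corollary~\ref{cor:main} does. The proportion one half also appears for quantum cat maps, where it is the largest possible weight of a periodic orbit \cite{FND03,FN04}.

The closest uncertainty principle is due to Cohen and Dyatlov \cite{CD26}, as part of announced work on entropy for hyperbolic surfaces. For phases $\Theta$ with $\partial_x\partial_y\log|\partial_x\partial_y\Theta|\ne0$, they improve on the volume bound when the two dimensions add up to about $1$. Our quantity $\Delta$ in \S\ref{s:nonlinear} is an integrated form of theirs, but our two dimensions may add up to almost $2$.

Several tools are borrowed. Measuring time by unstable expansion goes back in this context to \cite{Ri10,DJN22}. Lemma~\ref{lem:factor} is a form of the Cooley--Tukey factorization, used for Cantor sets in \cite{DJ17}. The functions $\Theta_z$ in \S\ref{s:nonlinear} are modeled on the templates of Tsujii and Zhang \cite{TZ23}, and the obstruction to affine holonomy is Plante's \cite{Pl81}. Lemma~\ref{lem:dolg} uses Dolgopyat's method \cite{Do98} in the form of \cite{DJ18a}. That nonlinearity supplies an average over dilations is a principle familiar from Hochman and Shmerkin \cite{HS12}.

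\subsection{Proof outline for Theorem~\ref{thm:main}}
In the time of $\psi$, every orbit has the same Ehrenfest time $T=\log_2h^{-1}$. Two stretches of an orbit that are $T$ apart are described by Fourier dual variables, so by Theorem~\ref{thm:FUP} they cannot both be typical for $\mu_s$. Hence at most half of a long quantum trajectory is typical for $\mu_s$. The maximum principle turns this into Theorem~\ref{thm:main}.

To prove Theorem~\ref{thm:FUP}, we approximate the Fourier submatrix in operator norm by a matrix whose rows have squared norm about $2^{-rL}$. This is trivial for $r=0$ and gives a power saving once $r>1$. We show that $r$ can always be increased by a fixed amount.

The submatrix is a twisted product of smaller ones of the same kind. A small dilation of the set of columns changes the twist but not the factors, and this gives a gain on average over dilations (Lemma~\ref{lem:dilation}). The small pieces of a dynamically defined set occur with many different dilations. These equidistribute unless the rows concentrate on certain porous sets (Lemma~\ref{lem:dolg}).

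To deal with those sets we run the argument twice. The first time, the set of rows is porous, and \cite{BD18} prevents the concentration. The outcome is an uncertainty principle between typical sets and porous sets, which is exactly what the second run requires.

\subsection{Structure of the paper}
\begin{itemize}
\item \S\ref{s:prelim} fixes the dynamical and semiclassical notation.
\item \S\ref{s:nonlinear} quantifies the nonlinearity of the holonomy and bounds oscillatory sums.
\item \S\ref{s:FUP} proves Theorem~\ref{thm:FUP}.
\item \S\ref{s:reduction} deduces Theorem~\ref{thm:main} from Lemma~\ref{lem:heavy}.
\item \S\ref{s:heavy} proves Lemma~\ref{lem:heavy}.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

Throughout, $\log$ has base $2$, $e(t)=e^{2\pi it}$, and $C,c>0$ may change from line to line.

\subsection{Anosov surfaces}\label{s:anosov}
Eigenfunctions lift to the orientation cover, so we assume that $M$ is oriented. Put $Z=S^*M$ and let $\omega$ be the restriction of the symplectic form to $Z$. We use the following standard facts \cite{FH19}.
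\begin{itemize}
\item The line bundles $E^\pm$ are orientable and span the contact planes. They are of class $C^{2-\varepsilon}$ for every $\varepsilon>0$ \cite{HK90}.
\item The weak stable and weak unstable leaves are dense, and are $C^\infty$ with uniform bounds.
\item $\mu_L$ is the only invariant probability measure with absolutely continuous conditional measures on weak unstable leaves. The same holds for weak stable leaves.
\end{itemize}

After averaging along the flow, we can choose $C^1$ sections $e^\pm$ of $E^\pm$ with $\omega(e^+,e^-)=1$ and
$$d\varphi_t\,e^\pm(z)=2^{\pm\tau(z,t)}e^\pm(\varphi_tz),\qquad\tau(z,t)=\int_0^t\chi(\varphi_sz)\,ds,$$
where $\chi>0$ is H\"older continuous. Define the flow $\psi$ by $\psi_{\tau(z,t)}z=\varphi_tz$. A measure $\nu$ is $\varphi$-invariant exactly when $\chi\nu$ is $\psi$-invariant, and then $\lambda^+(\nu)=\ln2\int\chi\,d\nu$.

On a small transversal to the flow, $\omega$ is an area form and the weak foliations cut out unstable and stable curves. Take a $C^1$ submersion that is constant on unstable curves. Its Hamiltonian vector field is tangent to them, and another choice of submersion multiplies this field by a constant on each curve. Its time parameter therefore defines a flow-invariant affine structure on unstable leaves.

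Let $\iota_z$ be the affine parametrization of the unstable leaf with $\iota_z(0)=z$ and $\iota_z'(0)=e^+(z)$. It is defined on all of $\R$, since the flow expands. Let $\fh^+_yz$ be the unique point such that the flow carries $\iota_z'(y)$ to $e^+(\fh_y^+z)$. Define $\fh^-_w$ in the same way on stable leaves. These are continuous flows, and
\begin{equation}\label{eq:affine}
\psi_\tau\fh^\pm_y=\fh^\pm_{2^{\pm\tau}y}\psi_\tau,\qquad d(\fh_y^\pm z,z)\le C|y|^{1/2}.
\end{equation}
Any $z'$ near $z$ is obtained from $z$ by applying $\fh^+,\psi,\fh^-$, in any prescribed order, for times $O(d(z,z')^{1/2})$.

Label by $(w,y)$ the orbit in which the local weak unstable leaf of $\fh_w^-z$ meets the local weak stable leaf of $\fh_y^+z$. These are $C^{2-\varepsilon}$ coordinates on a transversal. Define $\Phi_z$ by
$$\omega=2^{\Phi_z(w,y)}\,dy\wedge dw .$$
It is continuous in $(z,w,y)$. The affine parameters are $2^{\Phi_z}dy$ on unstable curves and $2^{\Phi_z}dw$ on stable curves. Hence $\Phi_z$ vanishes on both axes, and
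\begin{equation}\label{eq:comm}
\fh^+_{H_{z,w}(y)}\fh^-_wz=\psi_{\Phi_z(w,y)}\fh^-_{w'}\fh^+_yz,\qquad
H_{z,w}(y)=\int_0^y2^{\Phi_z(w,s)}ds,\quad w'=\int_0^w2^{\Phi_z(s,y)}ds .
\end{equation}
Indeed, both sides are the point of the orbit $(w,y)$ at which $e^+$ corresponds to $2^{-\Phi_z}\partial_y$. The map $H_{z,w}$ is the \emph{stable holonomy} in affine coordinates. By invariance of $\omega$,
\begin{equation}\label{eq:scaling}
\Phi_{\psi_\tau z}(2^{-\tau}w,2^\tau y)=\Phi_z(w,y).
\end{equation}
This extends $\Phi_z$ and \eqref{eq:comm} to $|wy|\le\varepsilon_0$, for a small constant $\varepsilon_0$. Reversing time exchanges the two foliations, so each statement about $\fh^+$ below has a counterpart for $\fh^-$.

\subsection{Atypical orbits}\label{s:atypical}
For a bounded Borel function $f$ on $Z$, a compact interval $I$, and $b>0$, let
$$\cB(f,I,b)=\Big\{z:\ \int_s^tf(\psi_\tau z)\,d\tau>-b\ \text{ for all }[s,t]\subset I\Big\}.$$
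This set is open if $f$ is lower semicontinuous. If the forward and backward Birkhoff averages of $f$ at $z$ exist and are nonnegative, then for each $\varepsilon>0$,
\begin{equation}\label{eq:birkhoff}
z\in\cB(f,[-2L,2L],\varepsilon L)\quad\text{for all large }L.
\end{equation}

Now let $f$ be Lipschitz with $\int f\chi\,d\mu_L<0$. By \eqref{eq:affine} we have \emph{bounded distortion}: if $|\tau|,|w|,2^L|y|\le10$, then applying $\psi_\tau$, $\fh^-_w$, or $\fh^+_y$ to $z$ changes the integrals of $f\circ\psi$ over subintervals of $[0,L]$ by at most $C$. Put
$$\G_L=2^{-L}\Z\cap[-2,2],\qquad Y^\pm_L(z,b)=\{y\in\G_L:\ \fh_y^\pm z\in\cB(f,\pm[0,L],b)\}.$$

\begin{lemma}\label{lem:LD}
There are $\gamma,C>0$, depending on $f$, such that $\#Y_L^\pm(z,b)\le C2^{b+(1-\gamma)L}$.
\end{lemma}

\begin{proof}
Let $S_n(z)=\int_0^nf(\psi_\tau z)\,d\tau$. Consider the law of $\psi_\tau\fh^+_yz$ for $(\tau,y)$ uniform in $[0,n]\times[0,1]$. As $n\to\infty$, with $z$ allowed to vary, every limit is invariant under $\psi$ and $\fh^+$, and so is proportional to $\chi\mu_L$.

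Thus we can fix $n$ with $\int_0^1(S_n(\fh_y^+z)+C')\,dy\le-1$ for all $z$, where $C'$ is the distortion constant. For small $s\in(0,1)$ and some $\gamma>0$ we get $\int_0^12^{s(S_n(\fh^+_yz)+C')}dy\le2^{-\gamma n}$. The map $\psi_n$ takes dyadic intervals of length $2^{-n}$ to unit segments, so induction gives $\int_0^12^{sS_{kn}(\fh_y^+z)}dy\le2^{-\gamma kn}$. Chebyshev's inequality and bounded distortion finish the proof.
\end{proof}

\subsection{Semiclassical definitions}
Let $\Op=\Op_h$ be a semiclassical quantization on $M$ \cite[Chapter 14]{Zw12}.

\begin{definition}\label{def:sc}
A \emph{semiclassical measure} is a measure $\mu$ for which there are $h_j\to0$ and normalized $u_j$ with $-h_j^2\Delta u_j=u_j$ and $\langle\Op_{h_j}(a)u_j,u_j\rangle\to\int a\,d\mu$ for all $a\in C_c^\infty(T^*M)$.
\end{definition}

Such a $\mu$ is an invariant probability measure on $Z$. Extend $\varphi_t$ to $T^*M\setminus0$ as the Hamiltonian flow of $|\xi|$, and extend functions on $Z$ homogeneously of degree $0$. Let $P$ be a real $C_c^\infty$ function of $-h^2\Delta$ that equals the square root on $[1/16,16]$, and put $U(t)=e^{-itP/h}$.

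For $\delta<1/2$, let $S_\delta$ be the class of symbols supported in $\{1/3\le|\xi|\le3\}$ with $|\partial^\beta a|\le C_\beta h^{-\delta|\beta|}$. The following hold uniformly on bounded subsets of $S_\delta$ \cite{Zw12,DJN22}:
$$\|\Op(a)\|\le\sup|a|+o(1),\qquad\Op(a)\Op(a')=\Op(aa')+O(h^{1-2\delta}).$$
The product is $O(h^\infty)$ if the supports are disjoint. Also $\frac ih[P,\Op(a)]=\Op(H_{|\xi|}a)+O(h^{1-2\delta})$. Integrating this gives Egorov's theorem: if $|t|\le C\log h^{-1}$ and $a\circ\varphi_s$ is bounded in $S_\delta$ for $s$ between $0$ and $t$, then
\begin{equation}\label{eq:egorov}
U(-t)\Op(a)U(t)=\Op(a\circ\varphi_t)+O(h^{1-2\delta}\log h^{-1}).
\end{equation}

To check its hypothesis we use the pointwise bound, for $k\ge1$ and $1/3\le|\xi|\le3$,
\begin{equation}\label{eq:deriv}
|d^k\varphi_t(\rho)|\le C_k2^{k|\tau(\rho,t)|}.
\end{equation}
This is clear for $k=1$. For $k\ge2$, write $\varphi_t$ as a composition of time-one maps and put $J_i=2^{|\tau(\rho,i)|}$. The chain rule and induction on $k$ give the bound $C\sum_i(J_t/J_i)J_i^k\le CJ_t^k$, where $i$ runs between $0$ and $t$.

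\section{Nonlinearity of the stable holonomy}\label{s:nonlinear}

A \emph{rectangle} is a set $R=[w,w']\times[y,y']$ in the coordinates of \S\ref{s:anosov}, contained in a box $\{|w|\le W,|y|\le V\}$ with $WV\le\varepsilon_0$. Let $|R|$ be its symplectic area, and put
\begin{gather*}
\Delta(R)=\Phi_z(w',y')-\Phi_z(w',y)-\Phi_z(w,y')+\Phi_z(w,y),\\
\var R=\osc_{[y,y']}\big(\Phi_z(w',\cdot)-\Phi_z(w,\cdot)\big).
\end{gather*}
Here $\osc$ is the diameter of the image. These quantities are invariant under the flow. They can be computed from the density of $\omega$ in any $C^1$ product coordinates, since relabeling the leaves adds functions of one variable to its logarithm.

\subsection{Variation on rectangles}

\begin{lemma}\label{lem:expansion}
If $WV\le\varepsilon_0$, there are functions $A,B$, depending on $z,W,V$, such that for $|w|\le W$ and $|y|\le V$,
$$\Phi_z(w,y)=yA(w)+wB(y)+O((WV)^{1.4}),\qquad\Phi_z(w,y)=O((WV)^{0.9}).$$
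\end{lemma}

\begin{proof}
By \eqref{eq:scaling} we may take $W=V=r$. On a transversal through $z$, choose coordinates $(x,\xi)$ with uniform $C^\infty$ bounds in which $\omega=dx\wedge d\xi$ and the unstable and stable curves through $z$ are $\{\xi=0\}$ and $\{x=0\}$. Write the unstable curves as $\xi=a(x,w)$ with $a(0,w)=w$, and the stable curves as $x=b(\xi,y)$ with $b(0,y)=y$. For the moment $w,y$ denote these labels.

Second differences of $w\mapsto a(\cdot,w)$ with step $t$ are $O(|t|^{1.99})$ in $C^0$ and $O(1)$ in every $C^k$. By interpolation they are $O(|t|^{1.95})$ in $C^3$. So this map is $C^{1.95}$ with values in $C^3$, and the same holds for $b$. Differentiating the two equations gives
$$\omega=\frac{a_wb_y}{1-a_xb_\xi}\,dy\wedge dw .$$
Let $c_1=a_{xw}(0,0)$ and $c_2=b_{\xi y}(0,0)$. Since $a(x,0)=b(\xi,0)=0$, Taylor's formula gives, modulo $O(r^{2.95})$,
\begin{gather*}
x=y+c_2wy,\qquad\xi=w+c_1wy,\qquad a_xb_\xi=c_1c_2wy,\\
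\ln a_w(x,w)=x\,a_{xw}(0,w)+c_3x^2=y\,a_{xw}(0,w)+c_1c_2wy+c_3y^2,
\end{gather*}
and likewise for $\ln b_y$. Therefore
$$\ln2\cdot\Delta([0,w]\times[0,y])=y\big(a_{xw}(0,w)-c_1\big)+w\big(b_{\xi y}(0,y)-c_2\big)+3c_1c_2wy+O(r^{2.95}).$$
The brackets are $O(r^{0.95})$. The affine parameter on the unstable axis is a multiple of $\int_0^ya_w(x,0)\,dx=y+O(y^2)$, and similarly on the stable axis. Passing to these parameters preserves the form of the expansion.
\end{proof}

In particular $|\Delta(R)|\le\var R\le C|R|^{0.9}$. The next result is a lower bound valid on every rectangle.

\begin{proposition}\label{prop:NL}
If $\varepsilon_0$ is small enough, then for all rectangles $R'\subset R$, with $\varrho=|R'|/|R|$,
\begin{equation}\label{eq:NL}
\var R\ge c|R|,\qquad\frac{c\varrho}{\log(2/\varrho)}\le\frac{\var R'}{\var R}\le C\varrho\log(2/\varrho).
\end{equation}
\end{proposition}

\begin{proof}
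1. Put $\Theta_{z,w}(y)=(\Phi_z(w,y)-y\Phi_z(w,1))/w$. By Lemma~\ref{lem:expansion}, on each bounded interval $\Theta_{z,w}-\Theta_{z,w'}=O(|w|^{0.4})$ when $|w|/2\le|w'|\le|w|$. So $\Theta_{z,w}$ converges as $w\to0$, at rate $O(|w|^{0.4})$, to a function $\Theta_z(y)$ that is continuous in $(z,y)$.

Let $S(R)=\Delta(R)/|R|$. Any rectangle has the form $R=[0,w]\times[0,1]$ for a suitable $z$. If $R'=[0,w]\times[y,y']\subset R$ and $y'-y\ge1/10$, then
\begin{equation}\label{eq:cut}
S(R')-S(R)=\frac{\Theta_z(y')-\Theta_z(y)}{y'-y}+O(|R|^{0.4})=O(1).
\end{equation}
The same holds for cuts in the other direction, with the stable counterpart of $\Theta_z$. Any $R'\subset R$ is reached by $O(\log(2/\varrho))$ such cuts, so
\begin{equation}\label{eq:slope}
|S(R')-S(R)|\le C\log(2/\varrho).
\end{equation}
It follows that $|R||S(R)|\le\var R\le C|R|(1+|S(R)|)$. Once the first inequality in \eqref{eq:NL} is known, $\var R$ is comparable to $|R|(1+|S(R)|)$, and \eqref{eq:slope} gives the rest.

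2. Suppose that $|R_k|\to0$ and $\var R_k/|R_k|\to0$. Write $R_k=[0,w_k]\times[-1,1]$ in the coordinates of $z_k$. At a limit point $z$ of the $z_k$, we have $\Theta_z=0$ on $[-1,1]$. Modulo affine functions of $y$,
$$\Theta_{\psi_\tau z}(y)=2^\tau\Theta_z(2^{-\tau}y),\qquad\Theta_{\fh_s^+z}(y)=\Theta_z(s+y).$$
The first identity follows from \eqref{eq:scaling}. The second follows from $\Phi_{\fh^+_sz}(w',y)=\Phi_z(w,s+y)-\Phi_z(w,s)$, in which $w'/w\to1$ as $w\to0$.

Since $\Theta_z(0)=\Theta_z(1)=0$, the closed set $\{z':\Theta_{z'}\equiv0\}$ contains the forward limit points of $z$ and is invariant under $\psi$ and $\fh^+$. Weak unstable leaves are dense, so this set is all of $Z$. The flip $(x,\xi)\mapsto(x,-\xi)$ exchanges the two foliations and reverses $\omega$, so the stable counterparts vanish too.

By \eqref{eq:cut}, $S(R')-S(R)=O(|R|^{0.4})$ for all $R'\subset R$. Hence there is a continuous flow-invariant function $\kappa$ with $S(R)=\kappa(z')+O(|R|^{0.4})$ for $z'\in R$. It is constant, and the rectangles $R_k$ show that it is zero. Since $\Delta$ is additive, subdividing gives $\Delta\equiv0$.

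Thus all stable holonomies are affine. The weak stable foliation then has a transverse affine structure, and the logarithm of the linear part of its holonomy is a homomorphism $\pi_1(Z)\to\R$. With a suitable sign convention, it is positive on every periodic orbit. But rotating the fibers joins the flip to the identity. So a periodic orbit and the orbit of the reversed geodesic have opposite homology classes, a contradiction.
\end{proof}

\subsection{Oscillatory sums}
A set $E\subset\R$ is \emph{$\varpi$-porous on scales $r_0$ to $r_1$} if every interval $J$ with $r_0\le|J|\le r_1$ contains an interval of length $\varpi|J|$ disjoint from $E$. Put $I_0=[-\varepsilon_0/4,\varepsilon_0/4)$.

\begin{lemma}\label{lem:dolg}
There is $\varpi>0$, depending only on $M$, such that the following holds for every $\eta\in(0,1/100)$ and all large integers $q$. Let $\sigma=2^{-4q}$, $d\ge q$, $|\xi|=2^d$, $K=\lceil2d/q\rceil$, and $z\in Z$. Let $\fm$ be a complex measure on $I_0$ with $|\fm|(I)\le\Lambda$ for all intervals of length at most $2^{-d/2}$.

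Then there are sets $E_1,\dots,E_K$, with $E_k$ being $\varpi$-porous on scales $2^{-(k+\eta)q}$ to $2^{-kq}$, such that every $y\in[-4,4)$ lying in at most $\eta K$ of them satisfies
$$\Big|\int e^{i\xi\Phi_z(w,y)}\,d\fm(w)\Big|^{1+\sigma}\le|\fm|(I_0)\,(2^{80\eta d}\Lambda)^\sigma .$$
\end{lemma}

\begin{proof}
1. Put $Q=2^q$, $\phi_w=\xi\Phi_z(w,\cdot)$, and $D(I,J)=\sup_{w,w'\in I}\osc_J(\phi_w-\phi_{w'})$. By \eqref{eq:NL}, $D(I,J)$ is comparable to $|\xi|\var(I\times J)$. Let $J_k$ be the $Q$-adic interval of length $Q^{-k}$ containing $y$. Let $\cP_k$ be the partition of $I_0$ into its maximal dyadic subintervals $I$ with $D(I,J_k)\le1$, and let $w_I$ be the left endpoint of $I$. These partitions become coarser as $k$ grows. The members of $\cP_0$ have length at most $C2^{-d}\le2^{-d/2}$, and $\cP_K=\{I_0\}$.

The \emph{children} of $I'\in\cP_k$ are the members of $\cP_{k-1}$ inside it. Call two children \emph{close} if $D(I^*,J_k)\le Q^{-1+4\eta}$, where $I^*$ joins their left endpoints.

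If $I'$ has several children, maximality gives $D(I,J_{k-1})\ge c$ for each of them, so $D(I,J_k)\ge Q^{-1-\eta}$. By \eqref{eq:NL}, an interval $I^*$ then contains at most $C(Q^{1+\eta}D(I^*,J_k))^2$ children. Hence $I'$ has at most $Q^3$ children, and each is close to at most $Q^{11\eta}$ of them.

2. Let $G_I=\int_Ie^{i(\phi_w-\phi_{w_I})}d\fm(w)$. Define $[G]_J=\sup(|J|/|J^*|)^{1-\eta}\osc_{J^*}G$, where $J^*$ runs over the $Q$-adic subintervals of $J$. By \eqref{eq:NL}, $[e^{i(\phi_w-\phi_{w'})}]_{J_k}\le1$ for $w,w'\in I\in\cP_k$. Put $N_0(I)=|\fm|(I)$, and for $I'\in\cP_k$ with $k\ge1$ put
$$\Sigma(I')=\sum_{I\text{ child of }I'}N_{k-1}(I),\qquad N_k(I')=\max\Big(\sup_{J_{k+1}}|G_{I'}|,\ \tfrac12\Sigma(I')\Big).$$
Thus $N_k$ depends on $y$ only through $J_{k+1}$. With $\epsilon=4Q^{-1+\eta}$, we claim that for $I\in\cP_k$,
\begin{equation}\label{eq:cone}
\sup_{J_{k+1}}|G_I|\le N_k(I),\qquad[G_I]_{J_{k+1}}\le\epsilon N_k(I).
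\end{equation}
This is clear for $k=0$. For the inductive step, write $G_{I'}=\sum_IG_Ie^{i(\phi_{w_I}-\phi_{w_{I'}})}$. Then $|G_{I'}|\le\Sigma$ on $J_k$ and $[G_{I'}]_{J_k}\le2\Sigma$, so $[G_{I'}]_{J_{k+1}}\le\epsilon\Sigma/2$. We also see that $N_k\le\Sigma$.

3. Ignore intervals of zero mass, and let $\Xi_k=\sum_{I\in\cP_k}N_k(I)^{1+\sigma}$. Given $J_k$, choose $I'\in\cP_k$ at random, with probability equal to its children's share of $\Xi_{k-1}$. Then choose two children $I_1,I_2$ independently with law $p_I=N_{k-1}(I)/\Sigma(I')$. Let $H\le3q$ be the entropy of this law. By Jensen's inequality, $(\sum p_I^{1+\sigma})^{-1}\le2^{\sigma H}\le1+\sigma H$. Therefore
\begin{equation}\label{eq:ratio}
\Xi_k/\Xi_{k-1}\le1+\sigma\,\E H-\E(1-N_k/\Sigma).
\end{equation}

Let $\pi$ be the probability that $I_1,I_2$ are not close. For fixed $I'$, the number $H$ is also the entropy of $I_2$ given $I_1$, so step 1 gives $\E H\le1+11\eta q+3q\pi$. If $\pi\le\eta$, then $\E H\le15\eta q$, and we put $E_k\cap J_k=\emptyset$. If $\pi>\eta$, let $E_k\cap J_k$ be the union of those $J_{k+1}$ for which $\E(1-N_k/\Sigma)<Q^{-3}$.

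The ratio \eqref{eq:ratio} is always at most $1+3q\sigma$, and is at most $1+15\eta q\sigma$ if $y\notin E_k$. So if $y$ lies in at most $\eta K$ of the sets, then $\Xi_K\le e^{18\eta qK\sigma}\Xi_0\le2^{80\eta d\sigma}\Xi_0$. Since $\Xi_0\le\Lambda^\sigma|\fm|(I_0)$, this is the required bound.

4. It remains to prove porosity when $\pi>\eta$. On $J_k$ write $G_{I'}/\Sigma=\sum p_Iu_I$, with $|u_I|\le1$, as in step 2. Then
\begin{equation}\label{eq:pairs}
1-|G_{I'}/\Sigma|^2=\sum_{I_1,I_2}p_{I_1}p_{I_2}(1-\operatorname{Re}u_{I_1}\bar u_{I_2})\ge\frac12\sum_{I_1,I_2}p_{I_1}p_{I_2}|1-u_{I_1}\bar u_{I_2}|^2 .
\end{equation}
Fix a pair that is not close, and put $\phi=\phi_{w_{I_1}}-\phi_{w_{I_2}}$. By \eqref{eq:cone}, $u_{I_1}\bar u_{I_2}$ is within $2\epsilon$ of a constant multiple of $e^{i\phi}$. Also $\osc_{J_k}\phi\le1$. Hence $\phi$ oscillates by at most $C\epsilon$ on the set $\{|1-u_{I_1}\bar u_{I_2}|\le\epsilon\}$.

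Let $J^*\subset J_k$ be any interval of length at least $\frac12Q^{-\eta}|J_k|$. By \eqref{eq:NL}, $\osc_{J^*}\phi\ge Q^{-1+2\eta}$, which is much larger than $\epsilon$. Cut $J^*$ into $l$ equal parts. By \eqref{eq:NL}, for some $l$ depending only on $M$, the oscillation on each part is at most $\frac1{10}\osc_{J^*}\phi$. So the above set misses one of the parts.

Consequently some part is missed with probability at least $\eta/l$. For $J_{k+1}$ inside this part, \eqref{eq:pairs} gives $\E(1-N_k/\Sigma)\ge\epsilon^2\eta/(4l)\ge Q^{-3}$. These intervals cover the middle half of the part, so we can take $\varpi=1/(4l)$.
\end{proof}

\section{Fractal uncertainty principle}\label{s:FUP}

\subsection{Fourier matrices}
Let $\D_n=\{0,\dots,2^n-1\}$. For $X\subset\D_n$ and $Y\subset\R$, let $\F_n(X,Y)$ be the $\D_n\times\G_n$ matrix with entries $2^{-n/2}e(xy)1_X(x)1_Y(y)$. Its norm is at most $3$. For $X,X'\subset\D_n$, the number $\cN_n(X,X')=\|\F_n(X,2^{-n}X')\|$ is at most $1$ and is symmetric in $X,X'$. We write $|A|_x$ for the $\ell^2$ norm of row $x$ of a matrix $A$.

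The \emph{windows of length $n$ at level $t$} of a set of rows $X\subset\D_L$, with $t+n\le L$, and of a set of columns $Y\subset\R$ are, respectively,
$$\{j\in\D_n:X\cap2^t(2^na+j+[0,1))\ne\emptyset\},\qquad\{j\in\D_n:Y\cap2^{-t-n}(2^na+j+[0,1))\ne\emptyset\},$$
where $a\in\Z$. A window of a window is a window. By \eqref{eq:affine} and bounded distortion, each window of $Y^\pm_L(z,b)$ with $t+n\le L$ lies in a set $2^nY_n^\pm(z',b+C)$.

Let $0=t_0<\dots<t_K=L$ and $n_k=t_k-t_{k-1}$. Write $x\in\D_L$ as $\sum2^{t_{k-1}}x_k$ with $x_k\in\D_{n_k}$. Given $X\subset\D_L$, let $X_k=X_k(x_{>k})$ be the window formed by the digits $x_k$ that occur together with $x_{>k}$.

A \emph{coding} of $Y\subset\G_L$ assigns to each $y\in Y$ a word $\bj\in\prod\G_{n_k}$ such that
\begin{equation}\label{eq:coding}
|2^{t_{k-1}}(y-c_k(j_{<k}))-j_k|\le10\cdot2^{-n_k},\qquad1\le k\le K,
\end{equation}
for some real functions $c_k$. Let $Y_k=Y_k(j_{<k})\subset\G_{n_k}$ contain all letters that occur after $j_{<k}$. Given $\D_{n_k}\times\G_{n_k}$ matrices $A_k$, which may depend on $(x_{>k},j_{<k})$, define their \emph{twisted product} by
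$$\Pi(A_1,\dots,A_K)(x,\bj)=\prod_{k=1}^Ke\big(2^{t_{k-1}}x_kc_k(j_{<k})\big)A_k(x_k,j_k).$$

\begin{lemma}\label{lem:factor}
We have $\|\Pi(A_1,\dots,A_K)\|\le\prod_k\max\|A_k\|$. Let $B_k=\F_{n_k}(X_k,Y_k)$. For every matrix $A$ of the same shape as $\Pi$, there is a matrix $A'$ with
$$\|\F_L(X,Y)-A'\|\le C_0^K\|\Pi(B_1,\dots,B_K)-A\|,\qquad|A'|_x\le C_0^K|A|_x\ \text{ for all }x.$$
The constant $C_0$ is absolute.
\end{lemma}

\begin{proof}
The twisted product is a composition of $K$ block diagonal maps, the $k$th of which takes functions of $(j_{\le k},x_{>k})$ to functions of $(j_{<k},x_{\ge k})$. This gives the first bound.

For $x\in X$ and $y\in Y$, condition \eqref{eq:coding} gives
$$2^{-L/2}e(xy)=\Pi(B_1,\dots,B_K)(x,\bj(y))\prod_ke\big(2^{-n_k}x_k\,r_k(y)\big),\qquad|r_k|\le10.$$
It also shows that $y\mapsto\bj(y)$ is at most $21$-to-one. Expanding the last exponentials in power series, we get $\F_L(X,Y)=\sum_lD_l\Pi(B_1,\dots,B_K)T_l$, with diagonal contractions $D_l$ and $\sum\|T_l\|\le C_0^K$. Take $A'=\sum D_lAT_l$.
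\end{proof}

Split $Y$ among unit intervals, use the periodicity of $e$, and code by binary digits. After enlarging $C_0$, we get
\begin{equation}\label{eq:product}
\|\F_L(X,Y)\|\le C_0^K\prod_k\max\cN_{n_k}(X',Y'),
\end{equation}
where $X',Y'$ run over the windows of length $n_k$ at level $t_{k-1}$.

The same power series argument compares discrete and continuous norms. For $X,X'\subset\D_n$ and $a\in\{\frac12,1\}$, the operator with kernel $2^{n/2}e(2^nwy)$ from $L^2(2^{-n}(X'+[0,a]))$ to $L^2(2^{-n}(X+[0,a]))$ has norm comparable to $\cN_n(X,X')$.

Fix an integer $l_0$ with $2^{-l_0}\le\varpi/64$. Call $X\subset\D_n$ \emph{porous} if none of its windows of length $l_0$ is all of $\D_{l_0}$. Then $2^{-n}(X+[0,\frac12])$ is $2^{-l_0-5}$-porous on scales $2^{-n}$ to $1$.

The theorem of Bourgain and Dyatlov \cite{BD18}, in the form given by the one-dimensional case of \cite[Theorem 1.1]{Co25}, says the following. If two subsets of $[-1,1]$ are $\varpi'$-porous on scales $h$ to $1$, then the kernel $h^{-1/2}e(wy/h)$ between them has norm at most $Ch^{\beta_0}$, where $C,\beta_0>0$ depend only on $\varpi'$. Hence
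\begin{equation}\label{eq:BD}
\cN_n(X,X')\le C2^{-\beta_0n}\quad\text{for porous }X,X'\subset\D_n .
\end{equation}

\subsection{Admissible sets}\label{s:admissible}
Fix a Lipschitz function $f$ with $\int f\chi\,d\mu_L<0$. Take $\gamma\in(0,1)$ so small that Lemma~\ref{lem:LD} holds and that porous subsets of $\D_n$ have at most $2^{l_0+(1-\gamma)n}$ elements. Fix $\eta\le\gamma/2000$ with $1/\eta\in\mathbb N$. Let $q$ be a large multiple of $1/\eta$, and put $m=\eta q$.

\begin{definition}
A set $E\subset\R$ is \emph{porous at level $t$} if its windows of length $m$ at level $t$ are porous.

It is \emph{$n$-sparse} if there are integer levels $t_i\in[0,n-m]$, spaced at least $q$ apart, and sets $E_i$ porous at level $t_i$, such that each point of $E$ lies in at least $\eta n/(2q)$ of the $E_i$.

A set $X\subset\D_L$ is \emph{$b$-admissible} if each of its windows $X'$, of any length $n$, satisfies
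\begin{equation}\label{eq:adm}
\#X'\le2^{b+(1-\gamma)n},\qquad\|\F_n(X',E)\|\le2^{b-n/q}\ \text{ for all $n$-sparse }E.
\end{equation}
\end{definition}

The following is the main estimate. The set $X$ need not have any dynamical structure.

\begin{proposition}\label{prop:main}
For every sufficiently large $q$ there are $\beta,C>0$, depending only on $M,f,\gamma,\eta,q$, such that
$$\|\F_L(X,Y_L^\pm(z,b))\|\le2^{Cb-\beta L}$$
for all $L,b\ge1$, all $z\in Z$, and all $b$-admissible $X\subset\D_L$.
\end{proposition}

We first show how to use it. Put $\varepsilon_1=(8C_0^2)^{-4/\eta}$, and call $X'\subset\D_m$ \emph{safe} if $\cN_m(X',X'')\le\varepsilon_1$ for every porous $X''\subset\D_m$.

\begin{lemma}\label{lem:criterion}
Let $b\ge1$ and $X,X^{(0)},X^{(1)},\ldots\subset\D_L$. Suppose that the windows of $X^{(k)}$ of length $m$ at levels in $[kq,(k+1)q)$ are safe. Suppose also that, among any $K$ consecutive indices $k\le L/q$, each $x\in X$ fails to lie in $X^{(k)}$ for at most $\eta K/4+b$ of them. Then the second condition in \eqref{eq:adm} holds with $Cb$ in place of $b$.
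\end{lemma}

\begin{proof}
Let $X'$ be a window of length $n$ at level $t$. Let $E$ be $n$-sparse, with levels $t_1,\dots,t_l$, where $l\le n/q+1$. The indices $k_i=\lfloor(t+t_i)/q\rfloor$ are distinct and lie among $n/q+2$ consecutive ones.

For each element of $X'$ choose a point of $X$ that gives rise to it. Split $X'$ into $2^l$ parts according to which $X^{(k_i)}$ contain that point. Split $E$ in the same way using the $E_i$. For any two parts, at least $\eta n/(4q)-b-1$ indices $i$ are shared. Applying \eqref{eq:product} with cuts at $t_i$ and $t_i+m$ gives
$$\|\F_n(X',E)\|\le4^lC_0^{2l+1}\varepsilon_1^{\eta n/(4q)-b-1}\le2^{Cb-n/q}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FUP} assuming Proposition~\ref{prop:main}]
Since $\nu$ is singular, there is a Lipschitz $f\le1$ with $\int f\chi\,d\mu_L<0$ and $\int(1-f)\,d\nu<\varepsilon/4$. Let $Z_f$ be the invariant set on which the forward and backward Birkhoff averages of $f$ exist and are positive. Then $\nu(Z_f)>1-\varepsilon/4$. Fix $\gamma,\eta$ as above.

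\emph{First application.} Take $q$ so large that porous subsets of $\D_m$ are safe, using \eqref{eq:BD}. By Lemma~\ref{lem:criterion} with $X^{(k)}=X$, every porous $X$ is $C$-admissible. Proposition~\ref{prop:main} gives $\beta_1,C_1>0$ such that, for all $n,b\ge1$,
\begin{equation}\label{eq:first}
\|\F_n(X,Y^-_n(z,b))\|\le2^{C_1b-\beta_1n}\quad\text{for all porous }X\subset\D_n .
\end{equation}

\emph{Second application.} We now choose a new $q$. Put $b_1=\beta_1m/(2C_1)$ and $\mathcal G=\cB(f,[-2q,2q],b_1)$. For large $q$, \eqref{eq:birkhoff} gives $\nu(Z_f\setminus\mathcal G)\le\varepsilon\eta/16$. For large $q$, \eqref{eq:first} also shows that all the sets $\D_m\cap2^mY_m^-(z,b_1+C)$ are safe, where $C$ is the distortion constant. Fix such a $q$.

Let $f'=1_{\mathcal G}-1+\eta/4$. By Markov's inequality, the Birkhoff average of $f'$ is nonnegative on $Z_f$ outside a set of measure at most $\varepsilon/4$. Hence for any $\varepsilon'>0$ and all large $L$, with $b=\varepsilon'L$, the open set
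$$\cV=\cB(f,[-2L,2L],b)\cap\cB(f',[-2L,2L],b)$$
has measure greater than $1-\varepsilon$.

By bounded distortion, $2^{-L}D^\pm(z)\subset Y_L^\pm(z,b+C)$. So by Lemma~\ref{lem:LD}, the set $X=D^-(z')$ satisfies the first condition in \eqref{eq:adm} with $Cb$ in place of $b$. Put
$$X^{(k)}=\{\lfloor2^Lw\rfloor:\ w\in[0,1),\ \psi_{\tau-L}\fh^-_wz'\in\mathcal G\text{ for some }\tau\in[kq,(k+1)q]\}.$$
The digits of $\lfloor2^Lw\rfloor$ at levels $t$ to $t+m$ correspond to the orbit of $\fh_w^-z'$ during $[t-L,t+m-L]$. Hence the windows of $X^{(k)}$ of length $m$ at levels in $[kq,(k+1)q)$ lie in sets $2^mY_m^-(z'',b_1+C)$, and are safe. The condition on $f'$ in the definition of $\cV$ gives the other hypothesis of Lemma~\ref{lem:criterion}.

Thus $X$ is $Cb$-admissible, and Proposition~\ref{prop:main} bounds $\cN_L(D^-(z'),D^+(z))$ by $2^{C\varepsilon'L-\beta L}$. The constants do not depend on $\varepsilon'$ or $L$. Take $\varepsilon'$ small and then $L$ large.
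\end{proof}

\subsection{Averaging over dilations}
Until the end of \S\ref{s:induction}, write $Y_L=Y_L^+$. Let $A\lesssim B$ mean $A\le2^{Cb}B$, with $C$ independent of $L,b,z,X$. For $r\ge0$, consider the following statement.

\smallskip
\noindent$\mathbf H(r)$: \emph{There is $\kappa>0$ such that for all $L,b\ge1$, all $z$, and all $b$-admissible $X$, some matrix $A$ satisfies}
$$\|\F_L(X,Y_L(z,b))-A\|\lesssim2^{-\kappa L},\qquad\max_x|A|_x^2\lesssim2^{-rL}.$$

The statement $\mathbf H(0)$ is trivial. Since $\|A\|^2\le2^L\max|A|_x^2$, the statement $\mathbf H(2)$ implies Proposition~\ref{prop:main}. So it suffices to prove that
\begin{equation}\label{eq:goal}
\mathbf H(r)\ \Longrightarrow\ \mathbf H(r+c_*),\qquad\text{with }c_*>0\text{ independent of }r\text{ and }\kappa .
\end{equation}

We will twice use the following \emph{truncation}. Given matrices $A,B$ and $s>0$, let $\mathsf R$ be the spectral projection of $B^*B$ onto $[s^2,\infty)$. Since $\mathsf R\le s^{-2}B^*B$, for every row $x$ and every set of columns $E$ we have
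\begin{equation}\label{eq:trunc}
\begin{gathered}
\|B-A\mathsf R\|\le\|B-A\|+s,\qquad|A\mathsf R|_x\le|A|_x,\\
|A\mathsf R|_x\le s^{-1}\|BA^*\delta_x\|,\qquad|A\mathsf R1_E|_x\le s^{-1}|A|_x\|B1_E\|.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:dilation}
Assume $\mathbf H(r)$. There is $\kappa'>0$ with the following property. Let $n$ be even, let $z\in Z$, and let $X\subset\D_{2n}$ be $b$-admissible. For $\lambda\in2^{-2n}\Z\cap[\frac12,2]$ there are matrices $A_\lambda$ such that
$$\|\F_{2n}(X,Y_{2n}(\psi_{\log\lambda}z,b))-A_\lambda\|\lesssim2^{-\kappa'n},\qquad2^{-2n}\sum_\lambda|A_\lambda|_x^2\lesssim2^{-2rn-\gamma n/4}\ \text{ for all }x.$$
\end{lemma}

\begin{proof}
Fix $\lambda_0\in2^{-n}\Z\cap[\frac12,2]$ and consider the $2^n$ values $\lambda\in[\lambda_0,\lambda_0+2^{-n})$. Put $\ell=\lambda/\lambda_0$ and $z_0=\psi_{\log\lambda_0}z$. Then $\fh_y^+\psi_{\log\lambda}z=\psi_{\log\ell}\fh^+_{y/\ell}z_0$.

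Code $y$ by $(j_1,j_2)$, where $j_1+2^{-n}j_2$ is the binary truncation of $y/\ell$ and $j_2\in[0,1)$. Then \eqref{eq:coding} holds with $c_1=0$ and $c_2=\ell j_1$. We may take
$$Y_1=Y_n(z_0,b+C),\qquad Y_2(j_1)=Y_n(\psi_n\fh^+_{j_1}z_0,b+C).$$
The factors $B_1=B_1^{x_2}$ and $B_2=B_2^{j_1}$ therefore do not depend on $\lambda$. Only the twist does. Choose approximants $A_1^{x_2},A_2^{j_1}$ by $\mathbf H(r)$, and put $B=\Pi(B_1,B_2)$ and $A=\Pi(A_1,A_2)$. Then $\|B-A\|\lesssim2^{-\kappa n}$.

Fix $x=(x_1,x_2)$. For $u\in\ell^2(\G_n)$ write $\hat u(s)=2^{-n/2}\sum_ju(j)e(sj)$. Multiplying out gives
$$(BA^*)(x',x)=1_{X_1(x_2')}(x_1')\;\hat u_{x_2'}\big(x_1'+\ell2^n(x_2'-x_2)\big),$$
where
$$u_{x_2'}(j)=1_{Y_1}(j)\,\overline{A_1^{x_2}(x_1,j)}\,\big(B_2^j(A_2^j)^*\big)(x_2',x_2)$$
is independent of $\lambda$. For every $I\subset\D_n$,
\begin{equation}\label{eq:usum}
\sum_{x_2'\in I}\|u_{x_2'}\|^2\lesssim2^{-2rn}\max_j\|1_IB_2^j\|^2 .
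\end{equation}

Let $I$ be a dyadic interval of length $2^{n/2}$, and apply \eqref{eq:product} with a cut at $n/2$. The second factor has a single row, so Lemma~\ref{lem:LD} gives $\|1_IB_2^j\|^2\lesssim2^{-\gamma n/2}$. Hence the terms with $|x_2'-x_2|\le2^{n/2}$ contribute $\lesssim2^{-2rn-\gamma n/2}$ to $\|BA^*\delta_x\|^2$, for every $\lambda$.

Now let $d=|x_2'-x_2|>2^{n/2}$. As $\lambda$ varies, the shift $\ell2^n(x_2'-x_2)$ runs through $2^n$ points with spacing comparable to $2^{-n}d$. By \eqref{eq:adm}, an interval of length $O(d)$ contains $\lesssim d^{1-\gamma}$ points of $X_1(x_2')$. So, as $x_1'$ and $\lambda$ vary, the argument of $\hat u_{x_2'}$ falls $\lesssim2^nd^{-\gamma}$ times in each of $O(2^n)$ consecutive unit intervals.

Parseval's identity for $\hat u$ and $\hat u'$ shows that the sum of $\sup|\hat u|^2$ over these intervals is at most $C\|u\|^2$. By \eqref{eq:usum} with $I=\D_n$, the remaining terms contribute $\lesssim2^{-2rn-\gamma n/2}$ on average over $\lambda$.

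Apply \eqref{eq:trunc} with $s=2^{-\gamma n/8}$, then apply Lemma~\ref{lem:factor}, and sum over $\lambda_0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}\label{s:induction}
We prove \eqref{eq:goal}. Let $k_0\ge32/\gamma$ be a large even integer, chosen in step 5 independently of $r$ and $\kappa$. For a large integer $n_0$, put
$$R=2qk_0,\qquad n=k_0n_0,\qquad N=6n,\qquad L=2RN+2n .$$
It is enough to treat such $L$, since Lemma~\ref{lem:factor} lets us append a block of bounded length. We factor $\F_L(X,Y_L(z,b))$ into $12Rk_0$ blocks of length $n_0$, followed by one of length $2n$. The number of blocks is bounded, so multiplying the implied constants over all blocks is harmless.

\medskip
\noindent1. \emph{Paths.} Choose a net $\mathcal S\subset Z$ of \emph{states} that contains $z$ and has $\#\mathcal S\le2^{C_2n_0}$, where $C_2$ depends only on $M$. We take it fine enough that for each $p\in\mathcal S$ and $j\in\G_{n_0}$ we can fix a state $p'=p\cdot j$ and numbers $|s|,|\tau|,|w|\le2^{-3n_0}$ with
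$$\fh^+_s\psi_{n_0}\fh^+_jp=\psi_\tau\fh^-_wp' .$$
Define $\Gamma_{p,j}:[-4,4]\to(-4,4)$ by $\Gamma_{p,j}(t)=j+2^{-n_0}(s+2^\tau H_{p',w}(t))$.

A \emph{path} $\ba$ consists of a state $p_0$ and letters $j_1,\dots,j_k$, with $k\le12Rk_0$. It visits the states $p_i=p_{i-1}\cdot j_i$ and has length $|\ba|=kn_0$. Put $\Gamma_\ba=\Gamma_{p_0,j_1}\circ\dots\circ\Gamma_{p_{k-1},j_k}$. Using \eqref{eq:affine}, \eqref{eq:comm}, and induction on $k$, we get
\begin{equation}\label{eq:shadow}
\psi_{|\ba|}\fh^+_{\Gamma_\ba(t)}p_0=\psi_{\tau_\ba(t)}\fh^-_{w_\ba(t)}\fh^+_tp_k,\qquad\Gamma_\ba'=2^{\tau_\ba-|\ba|},\qquad|\tau_\ba|,|w_\ba|\le2^{-2n_0}.
\end{equation}
By the first identity, $2^{|\ba|-\tau_\ba(0)}(\Gamma_\ba-\Gamma_\ba(0))$ is the holonomy $H_{p_k,w_\ba(0)}$. Differentiating gives
\begin{equation}\label{eq:tau}
\tau_\ba(t)=\tau_\ba(0)+\Phi_{p_k}(w_\ba(0),t).
\end{equation}
In particular, $\tau_\ba$ is uniformly H\"older with exponent $0.9$.

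\medskip
\noindent2. \emph{The coding.} Given $y\in Y_L(z,b)$, start with $p_0=z$ and $y^{(0)}=y$. Let $j_k\in\G_{n_0}$ be nearest to $y^{(k-1)}$, and solve $y^{(k-1)}=\Gamma_{p_{k-1},j_k}(y^{(k)})$ with $|y^{(k)}|\le1$. By \eqref{eq:shadow}, condition \eqref{eq:coding} holds with $c_k=\Gamma_{j_1\dots j_{k-1}}(0)$. By bounded distortion, $j_k\in Y_{n_0}(p_{k-1},b+C)$.

This gives a path $\bj$ of length $2RN$. Write it as $u_1v_1\cdots u_Rv_R$, where each piece is a path of length $N$ and so includes its initial state. Put
$$y_i=\Gamma_{v_i}(0),\qquad\ba=u_1v_1\cdots u_R,\qquad z(v_R)=\psi_N\fh^+_{y_R}p,$$
where $p$ is the initial state of $v_R$. Let $\lambda=\lambda(\bj)$ be a point of $2^{-2n}\Z$ nearest to $2^{\tau_\ba(y_R)}$.

We have $y=\Gamma_\ba(y_R+2^{-N}s)$ with $|s|\le1.1$. Since $\tau_\ba$ is H\"older, $2^{2RN}(y-\Gamma_\ba(y_R))$ is within $2^{-2n}$ of $\lambda s$. Take as last letter a point of $\G_{2n}$ nearest to $\lambda s$. It satisfies \eqref{eq:coding}, and by \eqref{eq:shadow} it lies in $Y_{2n}(\psi_{\log\lambda}z(v_R),b+C)$.

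\medskip
\noindent3. \emph{The approximant.} For each block of length $n_0$, take the matrix given by $\mathbf H(r)$ and truncate it with $s^2=2^{-n_0/q}$. The result $A_k$ depends on the earlier letters only through the state $p_{k-1}$. For the last block, take the matrix $A_{\lambda(\bj)}$ of Lemma~\ref{lem:dilation} at the point $z(v_R)$. Let $A$ be the twisted product of these matrices. By multilinearity, it differs from the twisted product of the true blocks by $\lesssim2^{-\kappa''L}$ in norm, for some $\kappa''>0$.

Fix a row $x$. Give the letter $j$, at step $k$ and from a given state, the weight $W(j)=2^{rn_0}|A_k(x_k,j)|^2$. By \eqref{eq:trunc} and \eqref{eq:adm},
\begin{equation}\label{eq:weights}
\sum_jW(j)\lesssim1,\qquad W(j)\lesssim2^{-\gamma n_0/2},\qquad\sum_{j\in E}W(j)\lesssim2^{-n_0/q}\ \text{ for $n_0$-sparse }E.
\end{equation}
The weight of a path is the product of the weights of its letters. Let $W(v,\lambda)$ be the total weight of the paths $\bj$ with $v_R=v$ and $\lambda(\bj)=\lambda$. We will show that
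\begin{equation}\label{eq:equi}
\sum_v\max_\lambda W(v,\lambda)\lesssim2^{-2n+\gamma n/8}.
\end{equation}
With Lemma~\ref{lem:dilation} this gives $|A|_x^2\lesssim2^{-rL-\gamma n/8}$. Lemma~\ref{lem:factor} then gives \eqref{eq:goal} with $c_*=\gamma/(8(12R+2))$.

\medskip
\noindent4. \emph{Reduction to one oscillatory sum.} By the chain rule and H\"older continuity,
$$\tau_\ba(y_R)=\tilde\tau+O(2^{-2n}),\qquad\tilde\tau=\sum_{i=1}^R\tau_{v_{i-1}u_i}(y_i),$$
where $v_0$ is the empty path at $z$. Majorize the indicator of an interval of length $C2^{-2n}$ by a nonnegative function with Fourier support in $[-2^{2n},2^{2n}]$. The left side of \eqref{eq:equi} is then at most
$$C2^{-2n}\int_{|\xi|\le2^{2n}}\sum_{v_1,\dots,v_R}\prod_{i=1}^RW(v_i)\,|G_i(y_i)|\,d\xi,\qquad G_i(t)=\sum_{u_i}W(u_i)e^{i\xi\tau_{v_{i-1}u_i}(t)}.$$
Here $u_i$ runs over the paths from the final state of $v_{i-1}$ to the initial state of $v_i$. The integrand is always $\lesssim1$. We claim that for $|\xi|=2^d$ with $\gamma n/8\le d\le2n$, and for each fixed $v_{i-1}$,
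\begin{equation}\label{eq:one}
\sum_{v_i}W(v_i)\,|G_i(y_i)|\lesssim2^{-n_0/q}.
\end{equation}
Summing over $v_R,\dots,v_1$ in turn, the integrand is then $\lesssim2^{-Rn_0/q}=2^{-2n}$ for these $\xi$, and \eqref{eq:equi} follows.

\medskip
\noindent5. \emph{Proof of \eqref{eq:one}.} Write $v=v_{i-1}$ and fix the initial state $p'$ of $v_i$. By \eqref{eq:tau},
$$G_i(t)=\int e^{i\xi\Phi_{p'}(w,t)}\,d\fm(w),\qquad\fm=\sum_uW(u)e^{i\xi\tau_{vu}(0)}\delta_{w_{vu}(0)} .$$
The total variations of these measures, summed over $p'$, are $\lesssim1$.

Let $I$ be an interval of length $2^{-d/2}$, with left endpoint $w_I$. Let $\bc$ consist of the last $k=\lfloor d/(2n_0)\rfloor$ letters of $u$. Fix the earlier letters, and let $p''$ be the state they lead to. If $w_{vu}(0)\in I$, then two applications of \eqref{eq:shadow} show that
$$\fh^+_{\Gamma_\bc(0)}p''\in\{\psi_\tau\fh^-_wz^*:\ |\tau|,|w|\le2\},\qquad z^*=\psi_{-kn_0}\fh^-_{w_I}p' .$$
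A bounded unstable segment meets a bounded piece of a weak stable leaf in boundedly many points. So $\Gamma_\bc(0)$ takes $O(1)$ values, and each value comes from at most $C^k$ paths $\bc$. Since $d\ge4n_0$, \eqref{eq:weights} gives
$$|\fm|(I)\lesssim2^{-\gamma kn_0/2}\le2^{-\gamma d/8}.$$

Apply Lemma~\ref{lem:dolg}. If $y_i$ lies in at most $\eta K$ of the sets $E_k$, then our choice of $\eta$ gives
$$|G_i(y_i)|\lesssim2^{-\sigma\gamma d/32}\le2^{-\sigma\gamma^2k_0n_0/256}.$$
Choose $k_0$ so that this is at most $2^{-(C_2+1)n_0}$. These paths $v_i$, summed over all $p'$, contribute $\lesssim2^{-n_0}$ to \eqref{eq:one}.

Suppose instead that $y_i$ lies in more than $\eta K$ of the $E_k$. The levels $kq$ are at most $4n+q<N$, and $Kq\ge8n_0$. So for some $s<N/n_0$, the point $y_i$ lies in at least $\eta n_0/(2q)$ of the sets $E_k$ with $sn_0\le kq\le(s+1)n_0-2q$.

Let $\ba'$ consist of the first $s$ letters of $v_i$. The next letter is within $5\cdot2^{-n_0}$ of $\Gamma_{\ba'}^{-1}(y_i)$. The map $2^{sn_0}\Gamma_{\ba'}$ is $2$-bi-Lipschitz and $2^{-l_0}\le\varpi/64$. Hence the $5\cdot2^{-n_0}$-neighborhood of $\Gamma_{\ba'}^{-1}(E_k)$ is porous at level $kq-sn_0$. So the next letter lies in an $n_0$-sparse set determined by $\ba'$.

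By \eqref{eq:weights}, such paths from $p'$ have total weight $\lesssim2^{-n_0/q}$. On them we bound $|G_i|$ by $|\fm|(I_0)$ and sum over $p'$. This proves \eqref{eq:one}, and with it Proposition~\ref{prop:main}. \qed

\subsection{Long orbits}
We will use Theorem~\ref{thm:FUP} in the following form.

\begin{corollary}\label{cor:long}
Let $\nu$ be as in Theorem~\ref{thm:FUP} and let $\eta_0>0$. There are $C,\beta>0$ and an open set $\cV$ with $\nu(\cV)>1-\eta_0$ such that the following holds. Let $z_\pm\in Z$, let $I\subset[0,T']$ be an interval, and let $\Omega_\pm\subset[-1,1]$ be Borel sets. Suppose that for all $y\in\Omega_+$ and $w\in\Omega_-$,
$$|\{\tau\in I:\psi_\tau\fh^+_yz_+\in\cV\}|+|\{\tau\in I:\psi_{\tau-T'}\fh^-_wz_-\in\cV\}|\ge(1+\eta_0)|I| .$$
Then the kernel $2^{T'/2}e(2^{T'}wy)$ has norm at most $C2^{-\beta|I|}$ from $L^2(\Omega_+)$ to $L^2(\Omega_-)$.
\end{corollary}

\begin{proof}
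Apply Theorem~\ref{thm:FUP} with $\varepsilon=\min(\eta_0,(8C_0)^{-1/\eta_0})$. Moving $z_+$ along $\psi$ rescales $y$, so we may assume that $T'$ is an integer. Splitting the sets and moving $z_\pm$ along $\fh^\pm$, we may assume that $\Omega_\pm\subset[0,1)$.

Take $K\ge|I|/L-2$ consecutive intervals of length $L$ in $I$, with integer endpoints. Split each of $\Omega_\pm$ into $2^K$ parts, according to the intervals during which the orbit visits $\cV$. Any two nonempty parts share at least $\eta_0K-4$ intervals.

Discretize the parts at scale $2^{-T'}$. If $[t,t+L]$ is shared, then their windows of length $L$ at level $t$ lie in sets $D^+(z)$ and $D^-(z')$. By \eqref{eq:product}, the norm is at most $C4^KC_0^{K+2}\varepsilon^{\eta_0K-4}\le C2^{-K}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} up to Lemma~\ref{lem:heavy}}\label{s:reduction}

Let $u=u_j$ and $h=h_j$ be as in Definition~\ref{def:sc}. We may assume that $\mu_s\ne0$. Let $\nu$ be the normalization of $\chi\mu_s$. Fix a small $\eta_0>0$, take $\cV$ from Corollary~\ref{cor:long}, and choose $\phi\in C_c(\cV;[0,1])$ with $\int\phi\,d\nu\ge1-\eta_0$. We will show that
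\begin{equation}\label{eq:half}
\int\phi\chi\,d\mu\le\Big(\frac12+2\eta_0\Big)\int\chi\,d\mu .
\end{equation}
The left side is at least $(1-\eta_0)\int\chi\,d\mu_s$. Letting $\eta_0\to0$ gives $\lambda^+(\mu_s)\le\frac12\lambda^+(\mu)$, which is the first claim of Theorem~\ref{thm:main}. The second follows because $\lambda^+(\mu_s)\ge(1-\alpha)\lambda_{\min}$.

\subsection{Partition of unity}
Let $\epsilon>0$ be small. The constants in $O(\epsilon)$, $O(\epsilon T)$, and $O(\sqrt\epsilon T)$ below depend only on $M$ and $\eta_0$. Put
$$T=\log h^{-1},\qquad t_0=\epsilon T,\qquad K=\big\lceil3/(\epsilon\eta_0\min\chi)\big\rceil .$$
Take a smooth map $F:Z\to\R^2$ within $\epsilon$ of $(\chi,\phi\chi)$, and let $\bar F=t_0^{-1}\int_0^{t_0}F\circ\varphi_s\,ds$. Its values lie within $\epsilon$ of the convex set
$$\mathcal D=\{(v',v''):\ \min\chi\le v'\le\max\chi,\ 0\le v''\le v'\}.$$
Choose a finite set $\mathcal A\subset\mathcal D$ and smooth functions $\zeta_v\ge0$, for $v\in\mathcal A$, supported within $3\epsilon$ of $v$ and summing to $1$ on the closed $\epsilon$-neighborhood of $\mathcal D$. Let $\zeta\in C_c^\infty((\frac12,2);[0,1])$ equal $1$ near $1$. Put $a_v=\zeta(|\xi|)\,\zeta_v(\bar F)$. By \eqref{eq:deriv}, these symbols lie in $S_{C\epsilon}$.

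For a word $\bv=v_0\cdots v_{K-1}\in\mathcal A^K$, put
$$A_\bv=U(t_0)\Op(a_{v_{K-1}})\cdots U(t_0)\Op(a_{v_0}).$$
The number of words does not depend on $h$. Let $\varkappa(v)=v''-(\frac12+2\eta_0)v'$, and call $\bv$ \emph{heavy} if $\varkappa(\bv):=\sum_k\varkappa(v_k)>0$.

\begin{lemma}\label{lem:heavy}
If $\epsilon$ is small enough, then $\|A_\bv\|\to0$ as $h\to0$ for every heavy word $\bv$.
\end{lemma}

\subsection{Proof of \eqref{eq:half} assuming Lemma~\ref{lem:heavy}}
Pass to a subsequence along which all the limits $c_\bv=\lim e^{iKt_0/h}\langle A_\bv u,u\rangle$ exist. Put
$$\Psi(s)=\sum_\bv c_\bv e^{s\varkappa(\bv)}=\lim\Big\langle\Big(e^{it_0/h}U(t_0)\Op\Big(\sum_ve^{s\varkappa(v)}a_v\Big)\Big)^Ku,u\Big\rangle .$$
For imaginary $s$ the symbol has modulus at most $1$, so $|\Psi(s)|\le1$. By Lemma~\ref{lem:heavy}, $\Psi$ is bounded in the half-plane $\operatorname{Re}s\ge0$. By the Phragm\'en--Lindel\"of principle, $|\Psi|\le1$ there.

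We have $U(t)u=e^{-it/h}u$ and $\Op(\sum a_v)u=u+o(1)$. So $\Psi(0)=1$, and therefore
$$0\ge\operatorname{Re}\Psi'(0)=K\lim\operatorname{Re}\Big\langle\Op\Big(\sum_v\varkappa(v)a_v\Big)u,u\Big\rangle .$$
The last symbol differs from $\zeta(|\xi|)\varkappa(\bar F)$ by $O(\epsilon)$. By \eqref{eq:egorov},
$$\langle\Op(\zeta(|\xi|)\varkappa(\bar F))u,u\rangle\to\int\varkappa(F)\,d\mu .$$
Hence $\int(\phi-\frac12-2\eta_0)\chi\,d\mu\le C\epsilon$. Letting $\epsilon\to0$ gives \eqref{eq:half}. \qed

\section{Proof of Lemma~\ref{lem:heavy}}\label{s:heavy}

We first find two stretches of the word, one Ehrenfest time apart, that spend a long time in $\cV$. We then reduce to a short propagation, linearize it, and apply Corollary~\ref{cor:long}. Put $\theta=\min\chi/(200\max\chi)$.

\subsection{Two stretches of a heavy word}
Let $\tau_k=t_0\sum_{i<k}v_i'$. Let $G$ be the piecewise affine function with $G(\tau_k)=t_0\sum_{i<k}v_i''$, so that $0\le G'\le1$.

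Suppose that $\varphi_{(l-i)t_0}\rho\in\supp a_{v_l}$ for $i\le l<k$, and let $z$ be the projection of $\rho$ to $Z$. Since $Kt_0=O(T)$, for $0\le s\le\tau_k-\tau_i$ we have
\begin{equation}\label{eq:clock}
\begin{gathered}
\tau(z,(k-i)t_0)=\tau_k-\tau_i+O(\epsilon T),\\
\int_0^s\phi(\psi_{s'}z)\,ds'=G(\tau_i+s)-G(\tau_i)+O(\epsilon T).
\end{gathered}
\end{equation}

For $\tau_*\in[0,\tau_K-2T]$, put
$$s_-=G(\tau_*+\theta T)-G(\tau_*),\qquad s_+=G(\tau_*+T+\theta T)-G(\tau_*+T).$$
The integral of each over $\tau_*$ is at least $\theta T(G(\tau_K)-3T)$. We have $\tau_K\ge3T/\eta_0$, and $G(\tau_K)>(\frac12+2\eta_0)\tau_K$ because $\bv$ is heavy. So we can fix $\tau_*$ with
\begin{equation}\label{eq:s}
s_-+s_+\ge(1+2\eta_0)\theta T .
\end{equation}

Choose $k_0<k_1<k_2<k_3$ such that the numbers $(\tau_{k_i}-\tau_*)/T$ are, up to $O(\epsilon)$,
$$\sqrt\epsilon,\qquad\tfrac12,\qquad\tfrac12+\theta,\qquad1+\theta-\sqrt\epsilon .$$
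Put $t=(k_2-k_1)t_0$, $\delta=\frac12-\frac14\sqrt\epsilon$, and
$$a_-=\prod_{k_0\le k<k_2}a_{v_k}\circ\varphi_{(k-k_1)t_0},\qquad a_+=\prod_{k_2\le k<k_3}a_{v_k}\circ\varphi_{(k-k_2)t_0}.$$
Since $t\le2\theta T/\min\chi$, the bound \eqref{eq:deriv} gives
\begin{equation}\label{eq:short}
\|\varphi_s\|_{C^k}\le C_kh^{-0.01k}\quad\text{for }|s|\le t .
\end{equation}

By \eqref{eq:clock}, on the supports of $a_\pm$ every flow map involved has $|\tau|\le\delta T$. So $a_\pm\in S_\delta$ by \eqref{eq:deriv}. The same argument applies to the partial products that arise when the factors $k_0,\dots,k_1-1$ are moved forward one step at a time, and when the factors $k_3-1,\dots,k_2$ are moved backward. The middle factors are covered by \eqref{eq:short}. Applying \eqref{eq:egorov} and the product formula a bounded number of times gives
$$\|A_\bv\|\le C\|\mathcal T\|+o(1),\qquad\mathcal T=\Op(a_+)U(t)\Op(a_-).$$

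\subsection{Localization}
Take real symbols $\vartheta_l$, bounded in $S_{0.48}$ and supported in balls of radius $h^{0.48}$, with $\sum\vartheta_l^2=1$ on $\{\frac12\le|\xi|\le2\}$. We arrange that each support meets boundedly many others.

Let $\vartheta=\sum\pm\vartheta_l$. By \eqref{eq:short}, the symbols $\vartheta\circ\varphi_{-s}$, for $0\le s\le t$, are bounded in $S_{0.49}\subset S_\delta$. Hence, uniformly in the signs,
$$\Op(\vartheta\circ\varphi_{-t})\,\mathcal T\Op(\vartheta)=\mathcal T\Op(\vartheta^2)+o(1).$$
Averaging over the signs gives $\mathcal T=\sum_l\Op(\vartheta_l\circ\varphi_{-t})\mathcal T\Op(\vartheta_l)+o(1)$. By the Cotlar--Stein lemma and the disjoint support property, it is enough to show that, uniformly in $l$,
$$\Op(b_+)U(t)\Op(b_-)=o(1),\qquad b_-=\vartheta_la_-,\quad b_+=(\vartheta_l\circ\varphi_{-t})\,a_+ .$$

We may assume that there is a point $\rho_-\in\supp b_-$. Let $\rho_+=\varphi_t\rho_-$, and let $z_\pm$ be the projections of $\rho_\pm$ to $Z$. Then $b_+$ is supported within $Ch^{0.47}$ of $\rho_+$.

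Choose charts from a fixed finite atlas around the base points of $\rho_\pm$. Let $V_\pm:L^2(M)\to L^2(\R^2)$ multiply by a cutoff equal to $1$ near the base point and transfer half-densities to the chart. Put $\mathcal U=V_+U(t)V_-^*$, and write $a^w$ for the Weyl quantization on $\R^2$. It suffices to show that $b_+^w\,\mathcal U\,b_-^w=o(1)$.

\subsection{Linearization}
Near $\rho_+$, the coordinate $y$ based at $z_+$ is a $C^{1.9}$ function. Let $\ell_+$ be its linearization at $\rho_+$ in the chart. Let $\ell_-$ be the linearization at $\rho_-$ of the coordinate $w$ based at $z_-$. Let $\ell$ be the linearization of $\ell_+\circ\varphi_t$ at $\rho_-$.

The plane $E^+\oplus E^-$ is symplectically orthogonal to the flow and radial directions. So $|\{\ell,\ell_-\}|$ is comparable to $2^{\tau(z_-,t)}$. Define $T'$ by $2\pi h|\{\ell,\ell_-\}|=2^{-T'}$. By \eqref{eq:clock},
$$T'=(1-\theta)T+O(\epsilon T).$$

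Choose $g_\pm\in C_c^\infty(\R;[0,1])$ equal to $1$ on $\ell_\pm(\supp b_\pm)$, supported in the $h^\delta$-neighborhood of that set, and with $|g_\pm^{(k)}|\le C_kh^{-\delta k}$. Since $\ell_\pm$ are affine, $g_\pm(\ell_\pm^w)=(g_\pm\circ\ell_\pm)^w$. Therefore
\begin{equation}\label{eq:insert}
b_+^w=b_+^wg_+(\ell_+^w)+o(1),\qquad b_-^w=g_-(\ell_-^w)b_-^w+o(1).
\end{equation}
We claim that
\begin{equation}\label{eq:intertwine}
b_+^w\big(g_+(\ell_+^w)\,\mathcal U-\mathcal U\,g_+(\ell^w)\big)b_-^w=o(1).
\end{equation}

Let $c_\pm$ be translates of $b_\pm$ by $O(h^{0.49})$. Cut $\ell_+$ off outside a fixed neighborhood of $\rho_+$ and apply \eqref{eq:egorov} in $S_{0.01}$. The error, including the changes of quantization, is $O(h^{0.97})$. The function $\ell_+\circ\varphi_t-\ell$ vanishes to second order at $\rho_-$. By \eqref{eq:short}, on $\supp c_-$ it is $O(h^{0.94})$, its gradient is $O(h^{0.46})$, and its derivatives of order $k\ge2$ are $O(h^{-0.01k})$. The composition formula now gives
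$$c_+^w(\ell_+^w\,\mathcal U-\mathcal U\,\ell^w)c_-^w=O(h^{0.94}).$$
For $|s|\le h^{-1/2}$, conjugation by $e^{is\ell_+^w}$ or $e^{is\ell^w}$ translates Weyl symbols by $O(h^{0.49})$. So by Duhamel's formula,
$$b_+^w\big(e^{is\ell_+^w}\mathcal U-\mathcal Ue^{is\ell^w}\big)b_-^w=O(|s|h^{0.94}).$$
Finally, $|\hat g_+(s)|\le C_kh^{0.47}(1+h^\delta|s|)^{-k}$ for all $k$. Thus $\int|s\hat g_+(s)|\,ds\le Ch^{-0.53}$, and the range $|s|>h^{-1/2}$ contributes $O(h^\infty)$. Fourier inversion proves \eqref{eq:intertwine}.

\subsection{End of the proof}
By \eqref{eq:insert} and \eqref{eq:intertwine}, it remains to show that $g_+(\ell^w)g_-(\ell_-^w)=o(1)$. By the Stone--von Neumann theorem, its norm is at most that of the kernel $2^{T'/2}e(2^{T'}wy)$ between the sets $\Omega_\pm=\supp g_\pm$. Let $I=[(\frac12-\theta)T,\frac12T]$.

Let $y\in\Omega_+$. There is a point of $\supp a_+$ whose projection to $Z$ is $z=\psi_{\tau'}\fh^-_{w'}\fh^+_{y'}z_+$, with $\tau',w'=o(1)$ and $|y-y'|\le2h^\delta$. By \eqref{eq:affine}, the points $\psi_\tau z$ and $\psi_\tau\fh^+_yz_+$ are $o(1)$ apart for $0\le\tau\le(\frac12-2\sqrt\epsilon)T$. Since $\supp\phi$ is a compact subset of $\cV$, \eqref{eq:clock} gives
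$$|\{\tau\in I:\psi_\tau\fh^+_yz_+\in\cV\}|\ge s_+-O(\sqrt\epsilon T).$$

The interval $I-T'$ is $[-\frac12T,(\theta-\frac12)T]$, up to $O(\epsilon T)$. So the same argument in backward time gives, for $w\in\Omega_-$,
$$|\{\tau\in I:\psi_{\tau-T'}\fh^-_wz_-\in\cV\}|\ge s_--O(\sqrt\epsilon T).$$
If $\epsilon$ is small, then by \eqref{eq:s} the two measures add up to at least $(1+\eta_0)|I|$. Corollary~\ref{cor:long} bounds the norm by $Ch^{\beta\theta}$. This proves Lemma~\ref{lem:heavy}, and completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
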